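\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Per}{\operatorname{Per}}

\title{Aperiodicity and Undecidability for Fibered Sphere Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

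\begin{abstract}
We study the densest packings of congruent spheres in $\R^{k+m}$ that are
invariant under a prescribed lattice $L$ of rank $m$. We prove that for every
$k\ge1$ and every sufficiently large $m$ there is an integral lattice $L$ for
which no densest packing has any translational symmetry outside $L$. In
particular, no periodic packing is optimal, so the analogue of the Zassenhaus
conjecture for fibered packings fails in every codimension. For $k=2$, $8$, and
$24$ this happens in cases where the linear programming bound is sharp. For each
$k\ge2$, we show that it is undecidable whether the optimal density equals a
given number, and undecidable whether a periodic packing attains it. The main
tool is a realization theorem, which constructs lattices whose deepest holes
have prescribed relative depths and prescribed additive relations.
\end{abstract}

\section{Introduction}

In every dimension in which the sphere packing problem has been solved, a lattice
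is optimal. Outside dimension $3$, this can be certified by the linear
programming (LP) bound of Cohn and Elkies~\cite{CE03}: magic functions were
constructed in dimension $8$ by Viazovska~\cite{Via17}, in dimension $24$ by Cohn
et al.~\cite{CKMRV17}, and in dimension $2$ in a recent preprint~\cite{Ope26}. In
general, periodic packings come arbitrarily close to the optimal density. The
Zassenhaus conjecture asserts that they attain it; see~\cite{MM22}.

The best packings known in low dimensions are stacks of parallel lattice layers.
Conway and Sloane~\cite{CS95} built their conjectural classification on such
\emph{fibered packings}, and Cohn and Rajagopal~\cite{CR24} found further examples
from colored configurations in the plane. Salmon~\cite{Sal26} developed LP bounds
for packings with a prescribed lattice fiber and determined the optimal density
in a number of cases. In each of them a periodic packing is optimal. The same is
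true in codimension $2$ whenever the covering radius of the fiber is at most
$\sqrt2$ times the sphere radius, by work of B\"or\"oczky, Heppes, and
Makai~\cite{BHM17}. It is natural to ask whether a fibered problem always has a
periodic solution, at least when its LP bound is sharp, and whether there is a
general method for solving such problems exactly. We show that the answer to each
question is no.

We use the setting of~\cite{Sal26}. Let $L\subset\R^m$ be a lattice, let
$r=\min(L)$ be its minimal distance, and put $\T=\R^m/L$. An \emph{$L$-fibered
packing} is an $r$-separated subset $P$ of the flat cylinder $\R^k\times\T$. Its
preimage in $\R^{k+m}$ is the set of centers of an $L$-invariant packing of
spheres of radius $r/2$. The two coordinates of a point of $P$ are its
\emph{base point} and its \emph{phase}, and the phases are unrestricted. Put
\[
 \delta_B(P)=\limsup_{R\to\infty}\ \sup_{y\in\R^k}
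 \frac{\#\big(P\cap((y+[0,R]^k)\times\T)\big)}{R^k},
 \qquad
 \delta_k(L)=\sup_P\delta_B(P).
\]
We call $P$ \emph{densest} if $\delta_B(P)=\delta_k(L)$. Let
$\Per(P)\supseteq L$ be the group of translations of $\R^{k+m}$ preserving the
preimage of $P$. The packing is \emph{periodic} if $\Per(P)$ has rank $k+m$.

Our main result is that \emph{for every $k\ge1$ and all sufficiently large $m$,
there is an integral lattice $L$ of rank $m$ such that $\Per(P)=L$ for every
densest $L$-fibered packing $P$}. We determine the optimal density exactly in
these examples. For $k=1$ the optimum follows an irrational rotation, so a
packing can be forced to be aperiodic when only one direction is left free. For
$k\ge2$ we prove more: every set of Wang tiles is simulated by a fibered problem.
This gives aperiodic problems with a sharp LP bound, and it shows that exact
questions about $\delta_k(L)$ are undecidable. Table~\ref{tab:results} lists the
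results. The ranks $m$ that we need are very large. We do not claim that our
packings are densest among all packings of $\R^{k+m}$, so the Zassenhaus
conjecture itself is not decided here.

\begin{table}[htbp]
\centering
\footnotesize
\caption{Results on $L$-fibered packings of congruent spheres in $\R^{k+m}$.}
\label{tab:results}
\vspace{0.5em}
\begin{tabular}{cll}
\toprule
Base $k$ & Conclusion & Reference\\
\midrule
\multicolumn{3}{l}{\textbf{For a suitable integral $L$ of each large rank}}\\
$k\ge1$ & no densest packing has a period outside $L$ & Thm.~\ref{thm:main}\\
$k\ge2$ & a given tiling system is simulated & Thm.~\ref{thm:simulation}\\
$2,8,24$ & the LP bound is sharp, and no periodic packing attains it & Thm.~\ref{thm:lp}\\
\midrule
\multicolumn{3}{l}{\textbf{With $L$ as input}}\\
$k\ge2$ & whether $\delta_k(L)$ equals a given number is undecidable & Thm.~\ref{thm:undecidable}\\
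$k\ge2$ & whether a periodic packing is densest is undecidable & Thm.~\ref{thm:undecidable}\\
\bottomrule
\end{tabular}
\end{table}

The closest earlier result that we know is due to Bowen and Radin~\cite{BR03}: in
hyperbolic space, for all but countably many radii, no periodic packing of
congruent balls is optimal. That phenomenon depends on curvature. In flat
geometry, forced aperiodicity is classical for sets of tiles~\cite{Ber66,Rob71},
and Greenfeld and Tao~\cite{GT24} obtained it for a single tile in the product of
$\Z^2$ with a finite abelian group. Fernique~\cite{Fer23} asks whether it can
occur for disks of several sizes. We know of no earlier example for congruent
spheres in a flat manifold.

As in~\cite{GT24}, our matching rules are stored in a compact factor. However,
the shape of a sphere cannot be designed, so the rules must come from the holes
of $L$, and all unintended phases must be controlled in a torus of arbitrarily
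large dimension. In particular, we need the covering radius of $L$ to be less
than $r$, whereas the classical bound of Butler~\cite{But72} gives only
$(1+o(1))r$. We begin with a random lattice of the kind used by
Rogers~\cite{Rog59} for coverings. We then deform the quadratic form so that more
than $m$ vectors in each of several cosets acquire prescribed lengths. The idea
of using the $m^2$-dimensional space of ellipsoids to control superlinearly many
lattice vectors is Klartag's~\cite{Kla25}, and our deformation is a variant of
the linear constructions used in ellipsoid fitting~\cite{SPW13,PTVW23}. The main
difficulty is to show that it creates no further deep holes.

\paragraph{Outline of the paper.} Section~\ref{sec:colored} states the realization
theorem and explains how it attaches labels to a packing.
Section~\ref{sec:solved} solves a family of problems with $k=1$ and a family with
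$k\ge2$, and Section~\ref{sec:consequences} deduces the results above.
Section~\ref{sec:random} contains the estimates on random lattices, and
Section~\ref{sec:deformation} proves the realization theorem.

\paragraph{Use of artificial intelligence.} This paper was written by an AI
system. No proof in it relies on a computer calculation, apart from the cited
magic functions in Theorem~\ref{thm:lp}.

\section{Colored Problems on a Flat Torus}\label{sec:colored}

For $t\in\T$, write $|t|$ for the distance from $t$ to $0$. Two points with phase
difference $t$ must have squared base distance at least $r^2-|t|^2$. The next
theorem says that the smallest values of this function can be prescribed, up to
a common scale.

\subsection{The realization theorem}

\begin{definition}[Exclusion rule]
An \emph{exclusion rule} is an even function
$\kappa:\Z^d\setminus\{0\}\to\Q_{\ge0}$ such that, for some $c>0$, we have
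$\kappa(\gamma)\ge c|\gamma|$ for all but finitely many $\gamma$.
\end{definition}

\begin{theorem}[Realization]\label{thm:realization}
Let $\kappa$ be an exclusion rule. For every sufficiently large $m$ there are an
integral lattice $L\subset\R^m$, a number $g>0$ with $g^2\in\Q$, and a
homomorphism $\tau:\Z^d\to\T$ with finite image, such that the function
\[
 G(t)=\frac{r^2-|t|^2}{g^2},\qquad r=\min(L),
\]
has the following properties.
\begin{enumerate}
\item[(a)] $G(\tau(\gamma))\le\kappa(\gamma)$ for every $\gamma\ne0$.
\item[(b)] If $t\in\T$ and $G(t)<1$, then there is $\gamma\ne0$ with
$|t-\tau(\gamma)|<r/9$ and $\kappa(\gamma)\le G(t)$. The last inequality is
strict unless $t=\tau(\gamma)$.
\item[(c)] $|\tau(\gamma)|>r/3$ whenever $\gamma\ne0$ is a sum of at most three
elements on which $\kappa<1$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{sec:deformation}.
\end{proof}

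For example, if $\min\kappa<1$, then the deep holes of $L$ are exactly the points
$\tau(\gamma)$ for which $\kappa(\gamma)$ is minimal.

\subsection{Packings as labeled configurations}

Fix data as in Theorem~\ref{thm:realization} and a number $D>0$. Write points of
the cylinder as $((g/D)x_i,t_i)$, and call $x_i$ the \emph{position} of the point.
The packing condition becomes
\begin{equation}\label{eq:packing}
 |x_i-x_j|^2\ge D^2G(t_j-t_i)\qquad(i\ne j).
\end{equation}

\begin{lemma}[Labels]\label{lem:labels}
\leavevmode
\begin{enumerate}
\item[(i)] If the elements $\gamma_i\in\Z^d$ are distinct and
$|x_i-x_j|^2\ge D^2\kappa(\gamma_j-\gamma_i)$ for $i\ne j$, then the points with
positions $x_i$ and phases $\tau(\gamma_i)$ form a packing.
\item[(ii)] In any packing, each pair $i\ne j$ with $|x_i-x_j|<D$ has a
\emph{label} $\gamma_{ij}\ne0$, determined by $t_j-t_i$, such that
$|x_i-x_j|^2\ge D^2\kappa(\gamma_{ij})$. Equality implies
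$t_j-t_i=\tau(\gamma_{ij})$. Setting $\gamma_{ii}=0$, we have
$\gamma_{ij}+\gamma_{jl}=\gamma_{il}$ whenever all three labels are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from (a). In (ii), \eqref{eq:packing} gives $G(t_j-t_i)<1$, so
(b) supplies $\gamma_{ij}$. The difference of two possible choices has image of
length less than $r/3$ under $\tau$, and so does
$\gamma_{ij}+\gamma_{jl}-\gamma_{il}$. Both vanish by (c).
\end{proof}

Labels belong to pairs of points. To attach symbols to single points, we use a
finite set $\Sigma$ and the \emph{roots} $e_{\sigma'}-e_\sigma\in\Z^\Sigma$, where
$\sigma\ne\sigma'$.

\begin{lemma}[Root labels]\label{lem:roots}
Let $I$ have at least three elements. Suppose that $u_{ij}\in\Z^\Sigma$ satisfy
$u_{ij}+u_{jl}=u_{il}$ for all $i,j,l\in I$, and that $u_{ij}$ is a root for
$i\ne j$. Then there are a unique sign $\epsilon$ and a unique map
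$\sigma:I\to\Sigma$ with $u_{ij}=\epsilon(e_{\sigma(j)}-e_{\sigma(i)})$.
\end{lemma}

\begin{proof}
Fix $i$. Any two of the roots $u_{ij}$ differ by a root, so they share their
positive term or their negative term, but not both. If two share their negative
term, then so does any third, since otherwise it would share its positive term
with both. Hence either all share a negative term, giving $\epsilon=1$, or all
share a positive term, giving $\epsilon=-1$. The cases are exclusive, and each
determines $\sigma$.
\end{proof}

\section{Two Exactly Solved Families}\label{sec:solved}

In this section, the distance between two points of a packing means the distance
between their positions.

\subsection{An Incommensurate Optimum for $k=1$}

The first family consists of two interleaved chains. At each step one chain must
advance slightly more than the other. The two excesses are incommensurable, and
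the chains may not drift apart.

\begin{theorem}[One free direction]\label{thm:one}
Let $k=1$. For every sufficiently large $m$ there is an integral lattice $L$ of
rank $m$ such that $\Per(P)=L$ for every densest $L$-fibered packing $P$.
\end{theorem}

\begin{proof}
Put
\[
 \alpha_1=\frac1{100},\qquad \alpha_2=\sqrt{51/50}-1=0.00995\ldots,\qquad
 \mu=1+\frac{\alpha_1\alpha_2}{\alpha_1+\alpha_2}<1.005,\qquad D=\frac52.
\]
Let $\Sigma=\{1,2\}\times\{1,2\}\times\Z/3$. For $\sigma=(c,f,j)$ and
$\sigma'=(c',f',j')$, call a nonzero element
$\gamma=(v,e_{\sigma'}-e_\sigma)\in\Z\oplus\Z^\Sigma$ \emph{legal} if
$j'-j\equiv v\pmod3$ and if, in case $v=0$, also $f=f'$. For legal $\gamma$ set
\[
 w(\gamma)=\begin{cases}
 1+\alpha_c\mathbf 1_{c=f}&\text{if $v=1$ and $c=c'$},\\
 1+\alpha_c\mathbf 1_{c=f'}&\text{if $v=-1$ and $c=c'$},\\
 0.9|v|&\text{otherwise}.
 \end{cases}
\]
Let $\kappa(\gamma)=w(\gamma)^2/D^2$ for legal $\gamma$, and
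$\kappa(\gamma)=\|\gamma\|_1\ge1$ otherwise. This is an exclusion rule. Let $L$
realize it. Every label in a packing is then legal. We show that the optimal
density of positions is $2/\mu$.

The map that sends $y$ to $y+\alpha_1$ for $y<0$ and to $y-\alpha_2$ for $y\ge0$
is a bijection of $[-\alpha_2,\alpha_1)$. A two-sided orbit gives
$f_i\in\{1,2\}$ and positions $x_{i,c}$, for $i\in\Z$ and $c\in\{1,2\}$, with
\[
 x_{i+1,c}-x_{i,c}=1+\alpha_c\mathbf 1_{c=f_i},\qquad
 |x_{i,1}-x_{i,2}|\le0.01.
\]
Lemma~\ref{lem:labels}(i), applied to the elements $(i,e_{(c,f_i,i)})$, gives a
packing. The weighted center
\begin{equation}\label{eq:center}
 \frac{\alpha_2x_{i,1}+\alpha_1x_{i,2}}{\alpha_1+\alpha_2}
\end{equation}
advances by $\mu$ at each step, so the density is $2/\mu$.

Now take any packing. Join points at distance less than $0.9$, and call the
connected components \emph{clusters}. Joined points have a label with $v=0$. Such
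labels have the form $\pm(0,e_{(1,f,j)}-e_{(2,f,j)})$, and no three of them sum to
zero. Hence each cluster has at most two points, and consecutive clusters are
separated by at least $0.9$. Call two consecutive two-point clusters
\emph{linked} if their midpoints are at most $1.05$ apart. Their lengths then sum
to at most $0.3$. Thus a linked pair has diameter at most $1.2$, and three
successively linked clusters have diameter at most $2.4<D$.

Every label has $|v|\le2$, so its second component is a root. By
Lemma~\ref{lem:roots}, each maximal run of linked clusters carries one sign, and
each of its points carries a symbol. In each cluster of the run, the two symbols
have the same entry $f$, and their first entries are $c=1$ and $c=2$. The four
labels from one cluster to the next have a common value of $v$. It is nonzero
because no three labels with $v=0$ sum to zero, and $|v|\le1$ because $1.2<1.8$.
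Consequently, for some $f\in\{1,2\}$,
\begin{equation}\label{eq:advance}
 \text{the point with first entry $c$ advances by at least }
 1+\alpha_c\mathbf 1_{c=f}\qquad(c=1,2).
\end{equation}

Define the center of a cluster by \eqref{eq:center} if it is linked to another,
and as its midpoint otherwise. Each center lies in the convex hull of its
cluster and within $0.001$ of the midpoint. Consecutive centers are at least
$\mu$ apart if the clusters are linked. They are more than $1.04$ apart if the
clusters have two points each and are not linked, and at least $0.9>3\mu/4$ apart
in all other cases. So consecutive clusters with $a$ and $a'$ points have centers
at least $\mu(a+a')/4$ apart, and the density is at most $2/\mu$.

Suppose that a densest packing has a period with nonzero base component. Then
every one of these inequalities is an equality. All consecutive clusters are
linked, and \eqref{eq:advance} is an equality for both values of $c$. The signed
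length of the clusters therefore changes by $\alpha_1$ or $-\alpha_2$ at each
step. It takes only finitely many values, which is impossible because
$\alpha_1/\alpha_2$ is irrational. If instead there is a period outside $L$ with
zero base component, then every cluster consists of two points with the same
position. By \eqref{eq:advance}, the density is then at most
$2/(1+\alpha_2)<2/\mu$.
\end{proof}

\subsection{Rigidity of Charted Configurations}

Let $B\subset\R^k$ be a lattice with minimal distance $1$, rational Gram matrix,
and basis $b_1,\dots,b_k$. Put $\beta=1/\covol(B)$. We do not assume that $B$ is a
good packing. The next lemma shows that labels alone can make it optimal.

Let $\lambda$ be a large integer. Call $X\subset\R^k$ \emph{charted} if there are
vectors $v(x,x')\in B$, defined for $x,x'\in X$ with $|x-x'|<5\lambda$, such that
\[
 v(x,x')+v(x',x'')=v(x,x''),\qquad
 0<|v(x,x')|\le|x-x'|\quad(x\ne x')
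\]
whenever the terms are defined. Then $X$ is $1$-separated, and
$x'\mapsto v(x,x')$ is injective on the points within distance $2\lambda$ of $x$.

Fix a smooth radial function $\psi_1$ of integral $1$ that is strictly decreasing
in the radius on the unit ball and vanishes outside it. Put
$\psi(x)=\lambda^{-k}\psi_1(x/\lambda)$ and $\varphi=\psi*\psi$. Since $\psi_1$ is
a mixture of indicators of balls of all radii in $(0,1)$, the function
$\psi_1*\psi_1$ has negative radial derivative on $(0,2)$. Its second derivative
at $0$ is also negative. Thus $\varphi$ is radially nonincreasing, vanishes beyond
$2\lambda$, and satisfies
\begin{equation}\label{eq:slope}
 -\varphi'(\rho)\ge c\lambda^{-k-2}\qquad(1\le\rho\le3\lambda/2).
\end{equation}
Constants in this subsection depend only on $\psi_1$ and the basis of $B$. Put
$\Phi=\sum_{p\in B}\varphi(p)$, and define the \emph{defect} at $x\in X$ by
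\[
 \df(x)=\Phi-\sum_{x'\in X}\varphi(x'-x).
\]
By injectivity, this is a sum of nonnegative terms, one for each $p\in B$. The
term is $\varphi(p)-\varphi(x'-x)$ if $p=v(x,x')$ for some $x'$ within $2\lambda$
of $x$, and it is $\varphi(p)$ otherwise.

\begin{lemma}[Rigidity]\label{lem:rigidity}
If $\lambda$ is sufficiently large, then every charted set $X$ has the following
properties.
\begin{enumerate}
\item[(i)] If $X$ lies in a cube of side $R$, then
$\#X+(2\beta)^{-1}\sum_{x\in X}\df(x)\le\beta(R+2\lambda)^k$.
\item[(ii)] If $X$ is nonempty and all defects vanish, then $X=x_0+UB$ for some
$U\in O(k)$, and $v(x,x')=U^{-1}(x'-x)$ for $|x-x'|\le\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta(x)$ be the sum of the defects at points within $1+\max_i|b_i|$ of $x$.
Suppose that $\Delta(x)\le\lambda^{-k-4}$, and put
$\zeta=\lambda^{k+2}\Delta(x)$. By \eqref{eq:slope}, every $p\in B$ with
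$|p|\le1.4\lambda$ equals $v(x,x_p)$ for a point $x_p$ with
$|x_p-x|=|p|+O(\zeta)$. The same argument at $x_{b_i}$ gives
$|x_p-x_{b_i}|=|p-b_i|+O(\zeta)$ for $|p|\le1.3\lambda$. By polarization,
\[
 \langle x_p-x,x_{b_i}-x\rangle=\langle p,b_i\rangle+O(|p|\zeta).
\]
Using this first for $p=b_j$ and then for general $p$, we obtain $U\in O(k)$ with
\begin{equation}\label{eq:local}
 x_p=x+Up+O(\lambda\zeta)\qquad(|p|\le1.3\lambda).
\end{equation}
These $x_p$ include all points of $X$ within $1.3\lambda$ of $x$. If all defects
vanish, then \eqref{eq:local} is exact, and $x$ and $x_{\pm b_i}$ give the same
$U$. This proves (ii).

For (i), let $Q$ be the concentric cube of side $R+2\lambda$, let $W$ be the
Voronoi cell of $B$, and set
\[
 a(y)=\sum_{x\in X}\psi(y-x)-\beta,\qquad
 a_0(y)=\sum_{p\in B}\psi(y-p)-\beta.
\]
Expanding the squares gives
\begin{equation}\label{eq:squares}
 \int_Qa^2=(\Phi-2\beta)\#X-\sum_{x\in X}\df(x)+\beta^2(R+2\lambda)^k,
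 \qquad \int_Wa_0^2=\Phi-\beta.
\end{equation}
By Poisson summation, $\|a_0\|_\infty$ decays faster than every power of $\lambda$.

Let $W_x$ be the part of $Q$ in the Voronoi cell of $x$ with respect to $X$. We
claim that
\begin{equation}\label{eq:cell}
 \int_{W_x}a^2\ge\Phi-\beta-C\|a_0\|_\infty\lambda^{k+4}\Delta(x).
\end{equation}
If $\Delta(x)>\lambda^{-k-4}$, the right side is nonpositive for large $C$.
Otherwise \eqref{eq:local} shows that $W_x$ contains $x+(1-C'\lambda\zeta)UW$, and
that $a(x+Uy)=a_0(y)+O(\lambda\zeta)$ for $y\in W$. The claim follows from the
inequality $s^2\ge s_0^2-2|s_0||s-s_0|$.

Since $X$ is $1$-separated, $\sum_x\Delta(x)\le C\sum_x\df(x)$. For large
$\lambda$, summing \eqref{eq:cell} therefore gives
$\int_Qa^2\ge(\Phi-\beta)\#X-\frac12\sum_x\df(x)$. Comparison with
\eqref{eq:squares} proves (i).
\end{proof}

\subsection{Tiling Systems as Fibered Problems}

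A \emph{tiling system} consists of a finite set $\Sigma_0$ and relations
$\mathcal R_1,\dots,\mathcal R_k\subseteq\Sigma_0\times\Sigma_0$. A \emph{tiling}
is a map $\omega:B\to\Sigma_0$ with $(\omega(p),\omega(p+b_i))\in\mathcal R_i$ for
all $p$ and $i$. Sets of Wang tiles are examples with $k=2$. Fix $\lambda$ as in
Lemma~\ref{lem:rigidity}, and put $D=5\lambda$.

\begin{theorem}[Simulation]\label{thm:simulation}
Let $k\ge2$ and fix a tiling system. For every sufficiently large $m$ there are
an integral lattice $L$ of rank $m$ and a number $g>0$ with $g^2\in\Q$ such that
the following hold with $\delta_*=\beta(D/g)^k$.
\begin{enumerate}
\item[(1)] $\delta_k(L)\le\delta_*$, with equality if and only if a tiling exists.
\item[(2)] Each tiling $\omega$ gives a packing $P_\omega$ of density $\delta_*$,
which is periodic if $\omega$ has $k$ independent periods.
\item[(3)] If $\delta_B(P)=\delta_*$, then some limit of translates of $P$ is
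congruent to a packing $P_\omega$, and $\Per(P)/L$ embeds in the group of periods
of $\omega$.
\item[(4)] $r^2-|t|^2\ge(g/D)^2$ for all $t\in\T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Sigma=\Sigma_0\times B/DB$, and identify $B\oplus\Z^\Sigma$ with $\Z^d$. For
$\sigma=(s,j)$ and $\sigma'=(s',j')$, call $\gamma=(v,e_{\sigma'}-e_\sigma)$
\emph{legal} if $v\ne0$, $j'-j=v+DB$, and
\[
 (s,s')\in\mathcal R_i\ \text{ if }v=b_i,\qquad
 (s',s)\in\mathcal R_i\ \text{ if }v=-b_i.
\]
Put $\kappa(\gamma)=|v|^2/D^2$ for legal $\gamma$, and $\kappa(\gamma)=\|\gamma\|_1$
otherwise. Let $(L,g,\tau)$ realize this exclusion rule. Since $\kappa\ge D^{-2}$,
part (4) follows from Theorem~\ref{thm:realization}(b).

Given a tiling $\omega$, put $\sigma(p)=(\omega(p),p+DB)$ and
\[
 P_\omega=\big\{\big((g/D)p,\ \tau(p,e_{\sigma(p)})\big):p\in B\big\}.
\]
This is a packing by Lemma~\ref{lem:labels}(i). Each period $p\in DB$ of $\omega$
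gives the period $((g/D)p,\tau(p,0))$ of $P_\omega$. This proves (2).

In any packing all labels are legal. By Lemma~\ref{lem:labels}(ii), the positions
are distinct, and the first components of the labels make them a charted set.
Lemma~\ref{lem:rigidity}(i) gives $\delta_k(L)\le\delta_*$.

Suppose that equality holds. Choose packings $P_j$ and cubes of side
$R_j\to\infty$ containing $(\beta+o(1))R_j^k$ positions of $P_j$. For part (3) we
take $P_j=P$. Restricting to a subset can only increase defects, so by
Lemma~\ref{lem:rigidity}(i) the defects of $P_j$ in its cube sum to $o(R_j^k)$.
By averaging, we can choose a point of each $P_j$ such that the total defect
within any fixed distance of it tends to zero. Translate these points to the
origin and pass to a locally convergent subsequence. Defects depend continuously
on positions, so the limit $P_\infty$ is a nonempty packing whose defects all
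vanish. If $P_j=P$, then $\Per(P)\subseteq\Per(P_\infty)$.

By Lemma~\ref{lem:rigidity}(ii), the positions of $P_\infty$ are $Up$ for $p\in B$.
For $0<|p-p'|\le\lambda$ the label is $(p'-p,u_{pp'})$, and $u_{pp'}$ is a root
because $p'-p\notin DB$. Equality holds in Lemma~\ref{lem:labels}(ii), so the phase
difference is the image of this label under $\tau$. Apply Lemma~\ref{lem:roots}
in the ball of radius $\lambda/2$ around each point of $B$. Neighboring balls share
at least three points, so we obtain one sign $\epsilon$ and one map
$\sigma:B\to\Sigma$. If $\epsilon=-1$, replace $U$ and $p$ by $-U$ and $-p$. In
both cases the labels become
\[
 \epsilon\big(p'-p,\ e_{\sigma(p')}-e_{\sigma(p)}\big).
\]
Their legality says that, after a shift of the origin of $B$, we have
$\sigma(p)=(\omega(p),p+DB)$ for a tiling $\omega$. Thus $P_\infty$ is congruent to
$P_\omega$, which completes the proof of (1).

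Finally, a period of $P_\infty$ preserves labels, so it acts on $B$ as a
translation preserving $\sigma$. If this translation is trivial, the period
fixes every point of $P_\infty$, because positions are distinct. It then lies in
$L$. This proves (3).
\end{proof}

\section{Aperiodicity, Sharp Bounds, and Undecidability}\label{sec:consequences}

We use three classical facts about finite sets of Wang tiles. There is a set
$\mathcal W_0$ that tiles the plane but has no tiling with a nonzero
period~\cite{Ber66,Rob71}. It is undecidable whether a given set tiles the
plane~\cite{Ber66}. It is also undecidable whether a given set has a doubly
periodic tiling~\cite{GK72}.

\begin{theorem}[Aperiodicity]\label{thm:main}
For every $k\ge1$ and every sufficiently large $m$ there is an integral lattice $L$
of rank $m$ such that every densest $L$-fibered packing $P$ of $\R^{k+m}$ has
$\Per(P)=L$. In particular, no periodic packing is densest.
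\end{theorem}

\begin{proof}
The case $k=1$ is Theorem~\ref{thm:one}. For $k\ge2$, form a tiling system with one
layer for each pair $i<j$. This layer is required to be a $\mathcal W_0$-tiling
in the directions $b_i,b_j$ and to be constant in the other basis directions.
Tilings exist, and none has a nonzero period. Apply
Theorem~\ref{thm:simulation}(1) and (3), with any choice of $B$.
\end{proof}

The cylinder LP bound of~\cite{Sal26} is the infimum of $f(0)/\int f$ over
continuous, integrable, positive-definite functions $f$ on $\R^k\times\T$ with
$\int f>0$ that are nonpositive at distance at least $r$ from the origin. Here
$\T$ has measure $1$. This infimum is at least $\delta_k(L)$.

\begin{theorem}[Sharp bounds without periodic optimizers]\label{thm:lp}
For $k\in\{2,8,24\}$, the lattice in Theorem~\ref{thm:main} can be chosen so that
the cylinder LP bound equals $\delta_k(L)$ and is attained by a function that is
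constant in the phase.
\end{theorem}

\begin{proof}
Let $B$ be the hexagonal, $E_8$, or Leech lattice, scaled to minimal distance $1$.
By~\cite{Ope26}, \cite{Via17}, and~\cite{CKMRV17}, respectively, there is a Schwartz
function $h$ on $\R^k$ with $\widehat h\ge0$, $h(x)\le0$ for $|x|\ge1$, and
$h(0)/\widehat h(0)=\beta$. Put $f(x,t)=h(Dx/g)$. If $|x|^2+|t|^2\ge r^2$, then
$|x|\ge g/D$ by Theorem~\ref{thm:simulation}(4). Hence $f$ is feasible, and its
value is $\delta_*=\delta_k(L)$.
\end{proof}

The case $k=2$ of this theorem is our only use of the preprint~\cite{Ope26}.

\begin{theorem}[Undecidability]\label{thm:undecidable}
Fix $k\ge2$. Neither of the following problems is algorithmically decidable, where
$L$ is given by an integer Gram matrix of arbitrary size.
\begin{enumerate}
\item[(1)] Given $L$ and $a\in\Q$, is $\delta_k(L)^2=a$?
\item[(2)] Given $L$, is some densest $L$-fibered packing periodic?
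\end{enumerate}
\end{theorem}

\begin{proof}
Take $B=\Z^k$. View a set $\mathcal W$ of Wang tiles as a tiling system by letting
$\mathcal R_i$ be equality for $i\ge3$. The rule $\kappa$ in the proof of
Theorem~\ref{thm:simulation} is computable from $\mathcal W$.

We can also compute a realization. Enumerate all positive definite integer Gram
matrices, rational numbers $g^2>0$, and rational matrices representing $\tau$, and
test (a)--(c) of Theorem~\ref{thm:realization}. Condition (a) needs checking only
for the finitely many $\gamma$ with $\kappa(\gamma)<r^2/g^2$, and (c) is a finite
condition. On a fundamental domain, $|t|^2$ is the minimum of a computable finite
list of rational quadratic polynomials. Thus (b) is a first-order sentence over
the reals, and it is decidable by Tarski's theorem. The search terminates by
Theorem~\ref{thm:realization}.

Now $\delta_*^2$ is rational, and $\delta_k(L)=\delta_*$ exactly when $\mathcal W$
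tiles. This proves (1). For (2), apply the construction to the union of
$\mathcal W$ and $\mathcal W_0$, with disjoint sets of edge colors. Then
$\delta_k(L)=\delta_*$. By Theorem~\ref{thm:simulation}(2) and (3), a periodic
packing is densest exactly when $\mathcal W$ has a doubly periodic tiling.
\end{proof}

\section{Random Lattices}\label{sec:random}

This section constructs the lattice that will be deformed in
Section~\ref{sec:deformation}.

\subsection{Conventions}

Fix an exclusion rule $\kappa$ on $\Z^d$, and let $m\to\infty$. Constants may depend
on $\kappa$. Put $\ell=\lceil2\log_2\log m\rceil$ and $n=m-\ell$. Choose a rational
number $\eta$ within $n^{-2}$ of $(2\log n)/n$, and set
\[
 \eps=10^{-3},\qquad N=n^{1+\eps},\qquad g^2=\frac{\eps\eta}{10},\qquad
 r^2=1+\eta+4g^2,\qquad K=\frac{10(d+4)}\eps.
\]
Let $F=\{0\}\cup\{\gamma:\kappa(\gamma)<K\}$. This is a finite symmetric set
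independent of $m$. Put $\kappa_0(0)=0$ and
$\kappa_0(\gamma)=\min(\kappa(\gamma),1)$ for $\gamma\ne0$.

For $v\in\R^m=\R^n\times\R^\ell$, let $\bar v$ be its projection to $\R^n$, and let
$v^\circ=\bar v/|\bar v|$. Given a lattice $L\subset\R^m$ and a homomorphism
$\tau:\Z^d\to\R^m/L$, we regard each $\tau(\gamma)$ as a coset in $\R^m$. A nonzero
vector $p\in\tau(\gamma)$ is \emph{pinned} if $\gamma\in F$ and $|p|^2\le r^2+g^2$.
Let $\cP$ contain one vector from each pair $\pm p$ of pinned vectors. We intend to
change the squared length of $p$ to $r^2-\kappa_0(\gamma)g^2$. Accordingly, define
\[
 b_p=\frac{r^2-\kappa_0(\gamma)g^2-|p|^2}{|\bar p|^2},\qquad
 H_p(v)=\frac{n\langle\bar v,p^\circ\rangle^2-|\bar v|^2}{n-1}.
\]
The quadratic form $H_p$ has trace zero, and $H_p(p^\circ)=1$. Let $Z$ be the
symmetric matrix indexed by $\cP$ with $Z_{pp}=0$ and $Z_{pq}=H_q(p^\circ)$ for
$p\ne q$.

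\begin{proposition}[The undeformed lattice]\label{prop:random}
For large $m$ there are a lattice $L\subset\Q^m$ of rank $m$ and a homomorphism
$\tau:\Z^d\to\Q^m/L$ with the following properties.
\begin{enumerate}
\item[(A)] If $|\gamma|\le2n$, $v\in\tau(\gamma)$, and $(v,\gamma)\ne(0,0)$, then
$|v|^2>1-(d+1)\eta$.
\item[(B)] $\#\cP<N$, every $p\in\cP$ has $|\bar p|^2>1-3\eta$, and
$\sum_{p\in\cP}\langle p^\circ,\theta\rangle^2<n^{2\eps}$ for all unit vectors
$\theta$.
\item[(C)] The operator norm of $Z$ is less than $n^{-1/5}$.
\item[(D)] If $|\gamma|\le n$, $0\ne v\in\tau(\gamma)$, and $|v|^2\le1+n^{-19/20}$,
then
\[
 \Big|\sum_{p\in\cP,\ p\ne\pm v}b_pH_p(v)\Big|<\eta n^{-2/5}.
\]
\item[(E)] For every coset $t\in\R^m/L$ and every unit vector $\theta\in\R^m$, there
is $v\in t$ with
\[
 \tfrac12<|v|^2<1+\eta+g^2,\qquad|\langle v,\theta\rangle|<g/4,
\]
such that either $\sum_{p\in\cP}b_pH_p(v)<g^2$, or $v$ is at distance less than
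$1/10$ from a pinned vector.
\end{enumerate}
\end{proposition}

Note that (B) implies
\begin{equation}\label{eq:crude}
 b_p=O(\eta),\qquad\sum_{p\in\cP}|H_p(v)|=O(n^{2\eps})|v|^2.
\end{equation}
We show that a random real pair $(L,\tau)$ satisfies (A)--(E) \emph{with high
probability}, meaning with probability tending to $1$. Almost surely, no vector in
a coset $\tau(\gamma)$ with $\gamma\in F$ has squared length exactly $r^2+g^2$. At
such a pair, (A)--(E) are open conditions on a basis of $L$ and a lift of $\tau$,
because the conclusions are strict inequalities and $t,\theta$ range over compact
sets. A rational pair is then obtained by approximation.

\subsection{Mean values and linear dependence}

Normalize Lebesgue measure on $\R^n$ so that the unit ball has measure $1$. Let
$L_0$ be a Haar-random lattice of covolume $1$ in this normalization, and put
$\T_0=\R^n/L_0$. Given $L_0$, let $\chi:\Z^q\to\T_0$ be a uniformly random
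homomorphism. Consider the lattice
\[
 M=\{(u,y)\in\R^n\times\Z^q:u\in\chi(y)\}.
\]
We give $\R^n\times\Z^q$ the product of Lebesgue and counting measure.

\begin{lemma}[Mean value formula]\label{lem:mean}
Let $j<n$, and let $f\ge0$ be measurable on $(\R^n\times\Z^q)^j$. The sum of $f$ over
linearly independent $j$-tuples in $M$ has expectation $\int f$.
\end{lemma}

\begin{proof}
For $q=0$ this is the theorem of Siegel and Rogers~\cite{Sie45,Rog55}. In general,
fix $y_1,\dots,y_j$. After applying an element of $\mathrm{GL}_j(\Z)$ to the tuple,
we may assume that $y_1,\dots,y_i$ are independent and the other $y$'s are zero.
The tuple is then independent exactly when $u_{i+1},\dots,u_j\in L_0$ are. Given
$L_0$, the cosets $\chi(y_1),\dots,\chi(y_i)$ are independent and uniform, so the
sums over $u_1,\dots,u_i$ average to integrals. Apply the case $q=0$ to the
remaining sums.
\end{proof}

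The next lemma is a version, for several cosets at once, of the Poisson
approximation of Rogers and Schmidt~\cite{Rog58,Sch58}. Let $Y\subset\Z^q$ be finite,
nonempty, and symmetric, let $\rho\ge1$, and put $V=\rho^n\#Y$. Let $\cX$ be the
set of nonzero $(u,y)\in M$ with $|u|\le\rho$ and $y\in Y$, taken up to sign. Its
\emph{Poisson model} is the Poisson process of unit intensity on the same region,
modulo sign.

\begin{lemma}[Short dependencies]\label{lem:dependence}
\leavevmode
\begin{enumerate}
\item[(i)] If $V\le n^2$, then with probability at least $1-e^{-n/25}$, every subset
of $\cX$ of size at most $n/20$ is linearly independent.
\item[(ii)] If $V\le\exp(n^{1/20})$, there is an event $\Omega$ of probability at
least $1-e^{-n/25}$ with the following property. Let $j\le\sqrt n$ and $|f|\le1$,
and let $S_f$ be the sum of $f$ over $j$-tuples of distinct elements of $\cX$.
Then $\E[\mathbf 1_\Omega S_f]$ is within $e^{-n/25}$ of the expectation of $S_f$ in
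the Poisson model.
\end{enumerate}
\end{lemma}

\begin{proof}
A tuple of $j$ distinct elements of $\cX$ that has rank $j-1$ satisfies a
primitive relation $a\in\Z^j$. The elements are nonzero and distinct up to sign, so
$|a|^2\ge3$. Complete $a$ to a unimodular matrix and apply Lemma~\ref{lem:mean}. For
fixed $a$ and $y_1,\dots,y_j$, the expected number of such tuples is at most
\[
 \int\prod_{i=1}^j\mathbf 1_{|u_i|\le\rho}\ \delta_0\Big(\sum_ia_iu_i\Big)\,du_1\cdots du_j.
\]
Majorize each indicator by the Gaussian $\exp(n(1-|u_i|^2/\rho^2)/2)$. By
Stirling's formula its integral is at most $n\rho^n$. Convolving the Gaussians
bounds the display by $(n\rho^n)^{j-1}(e/|a|^2)^{n/2}$. There are at most
$(3\sqrt h)^j$ vectors $a$ with $|a|^2=h$. Hence the expected number of tuples with
$|a|^2\ge h_0$ is at most
\begin{equation}\label{eq:relations}
 \sum_{h\ge h_0}(3nV\sqrt h)^j(e/h)^{n/2}.
\end{equation}
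For $j\le2\sqrt n$ and $h_0=3$, this is at most $e^{o(n)}(e/3)^{n/2}$, which is less
than $e^{-n/24}$ in both cases of the lemma.

A minimal dependent set of size $j$ has $|a|^2\ge j$. If $V\le n^2$ and
$\sqrt n\le j\le n/20$, then \eqref{eq:relations} with $h_0=\sqrt n$ is at most
$C^nn^{3n/20-19n/80}=C^nn^{-7n/80}$. Summing over $j$ proves (i).

For (ii), let $\Omega$ be the event that all subsets of size at most $\sqrt n$ are
independent. By Lemma~\ref{lem:mean}, the sum of $f$ over independent tuples has
exactly the Poisson expectation, and it equals $S_f$ on $\Omega$. Off $\Omega$, each
independent $j$-tuple extends to a tuple of corank one and length at most
$2\sqrt n$: append the elements of a small dependent set one at a time. So the
error is bounded by the expected number of these longer tuples, which we have
just estimated.
\end{proof}

We need two more standard facts. First, Rogers~\cite{Rog58} proved that a Borel set
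of measure $V\le V_n:=\frac n4\log\frac{27}{16}-3\log n$ is missed by a uniformly
random coset of the random lattice $L_0$ with probability
\begin{equation}\label{eq:void}
 e^{-V}+O(e^{-V_n});
\end{equation}
see also~\cite[Theorem~2.3]{ORW22}. Second, there is an absolute constant $C_0$ such
that $j\le n$ independent uniform unit vectors $u_i\in\R^n$ satisfy
\begin{equation}\label{eq:bessel}
 \sum_i\langle u_i,\theta\rangle^2\le C_0\quad\text{for all unit vectors }\theta
\end{equation}
with probability at least $1-e^{-2n}$~\cite[Theorem~4.6.1]{Ver18}.

\subsection{The pinned vectors}

Take $q=\ell+d$, and define
\[
 \tau(\gamma)=\big\{(u,z/\sqrt n):z\in\Z^\ell,\ u\in\chi(z,\gamma)\big\},
 \qquad L=\tau(0).
\]

\begin{proof}[Proof of Proposition~\ref{prop:random}(A)--(D)]
For fixed $a$, Lemma~\ref{lem:mean} bounds the expected number of $v\in\tau(\gamma)$
with $(v,\gamma)\ne(0,0)$ and $|v|^2\le1+a\eta$ by
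\[
 \sum_{z\in\Z^\ell}\big(1+a\eta-|z|^2/n\big)_+^{n/2}
 \le(1+o(1))\,n^a\sum_{z\in\Z^\ell}e^{-|z|^2/2}=n^{a+o(1)}.
\]
Taking $a=-d-1$ gives (A) with high probability. Since $r^2+g^2=1+(1+\eps/2)\eta$,
the expected size of $\cP$ is $o(N)$. The expected number of pinned vectors with
$|\bar p|^2\le1-3\eta$ is at most a constant times
\[
 \sum_z\min\big(n^{-3},n^2e^{-|z|^2/2}\big)\le n^{-1/2}\sum_ze^{-|z|^2/4}=o(1).
\]
We may therefore include $|\bar p|^2>1-3\eta$ in the definition of a pinned vector
for the rest of this section. Then $b_p=O(\eta)$, and pinned vectors have
$|z|^2\le11\log n$.

There are $n^{o(1)}$ such $z$, so Lemma~\ref{lem:dependence}(i) applies. With high
probability, any $j=\lfloor n/\log^2n\rfloor$ or fewer elements of $\cP$ come from
independent elements of $M$. By Lemma~\ref{lem:mean}, the expected number of such
independent subsets whose directions $p^\circ$ violate \eqref{eq:bessel} is at most
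$jN^je^{-2n}=o(1)$. Splitting $\cP$ into $\lceil N/j\rceil$ subsets proves (B).

For (C) and (D), use Lemma~\ref{lem:dependence}(ii) with $\rho^2=1+n^{-19/20}$ and
$Y=\{(z,\gamma):|z|^2\le2n,\ |\gamma|\le n\}$. Here $V\le\exp(n^{1/20})$. In the Poisson
model, the directions $p^\circ$ are independent, uniform up to sign, and independent
of the coefficients $b_p$.

For unit vectors $u,v$ and a uniform unit vector $w$, the variable $nH_w(u)$ is
centered and has bounded subexponential norm. Moreover, the Funk--Hecke formula
gives
\[
 \E\,H_w(u)H_v(w)=\frac{2H_v(u)}{(n-1)(n+2)}.
\]
Sort the closed walks of length four by their number of distinct vertices. The
Poisson expectation of $\operatorname{tr}Z^4$ is then
$O(N^4n^{-6}+N^3n^{-4}+N^2n^{-4})=O(n^{-1+3\eps})$. Lemma~\ref{lem:dependence}(ii) and
Markov's inequality prove (C).

For fixed $u$ with $|u|\le\rho$, let $S=\sum_pb_pH_p(u)$ in the Poisson model.
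Campbell's formula gives $\E e^{aS}\le\exp(CNa^2\eta^2/n^2)$ for $|a|\le cn/\eta$. Take
$a=\pm n/(\eta\sqrt N)$ and $j=2\lceil n^{1/20}\rceil$. Then
\[
 \E S^j\le\big(Cj\eta\sqrt N/n\big)^j\le\big(\eta n^{-2/5}/e\big)^j.
\]
By the Mecke formula, the nonnegative statistic
\[
 \sum_{\xi=(u,y)\in\cX}\Big(\frac{n^{2/5}}\eta\sum_{p\ne\xi}b_pH_p(u)\Big)^j
\]
has Poisson expectation at most $Ve^{-j}=o(1)$. It expands into at most $j^j$ sums
over tuples of at most $j+1$ distinct elements, with summands bounded by $n^j$. The
total error from Lemma~\ref{lem:dependence}(ii) is at most $(jn)^je^{-n/25}=o(1)$.
So the statistic is less than $1$ with high probability, which proves (D).
\end{proof}

\subsection{Uniform control of all cosets}

Property (E) concerns every coset, so we need exceptional sets of measure less
than that of a small ball. We first find many nearly orthogonal short vectors in
each coset. We then show that if the deformation lengthens most of them, there
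is a small linearly independent witness, to which Lemma~\ref{lem:mean} applies.

\begin{proof}[Proof of Proposition~\ref{prop:random}(E)]
Let $\mathcal A=\{u\in\R^n:1\le|u|^n\le1+n/5\}$ and $s=\lfloor n/20\rfloor$. The shell
$\mathcal A$ has measure $n/5$, and $1\le|u|^2\le1+\eta$ on it. A \emph{frame} in a
coset $x\in\T_0$ is a set of $s$ vectors in $x\cap\mathcal A$ whose directions satisfy
\eqref{eq:bessel}. We treat a uniformly random $x\in\T_0$ as the value of $\chi$ on one
extra generator, so that Lemmas~\ref{lem:mean} and~\ref{lem:dependence} apply to it.

\emph{Step 1: frames exist.} Divide $\mathcal A$ into $2s$ parts of equal measure. If
$\#(x\cap\mathcal A)<s$, then $x$ misses some $s$ of them. By \eqref{eq:void}, this has
probability at most $2\cdot4^se^{-n/10}$. By Lemma~\ref{lem:dependence}(i), any $s$
points of $x\cap\mathcal A$ are independent in $M$, except with probability $e^{-n/25}$.
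The expected number of independent $s$-subsets violating \eqref{eq:bessel} is at most
$e^{-2n}(n/5)^s/s!$. Altogether, $x$ has no frame with probability at most $e^{-n/40}$.

We now use Rogers's squaring argument~\cite{Rog59}. Let $U_0\subset\T_0$ be the set of
cosets without a frame, and write $|U_0|$ for its measure. This set depends only on
$L_0$, and $n|U_0|\le e^{-n/50}$ with high probability. For $1\le i\le\ell$, put
$U_i=U_{i-1}\cap(U_{i-1}-\chi(e_i,0))$. Given the earlier choices, the expectation of
$|U_i|$ is $|U_{i-1}|^2$. Hence $n|U_i|\le(n|U_{i-1}|)^2$ for all $i$, except with
probability $\ell/n$. With high probability, then,
\begin{equation}\label{eq:squaring}
 |U_\ell|\le\exp(-n\log^2n/50).
\end{equation}
If $x\notin U_\ell$, then $x+\chi(z,0)$ has a frame for some $z\in\{0,1\}^\ell$.

\emph{Step 2: resonant cosets are rare.} Call $x\in\T_0$ \emph{resonant} if there are
sets $I\subseteq x\cap\mathcal A$ and $J\subseteq\cP$, with the vectors $u\in I$ and
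$\bar p$ for $p\in J$ jointly linearly independent, that satisfy one of the following.
\begin{enumerate}
\item[(R1)] $\#I=\#J=\lfloor n^{1/10}\rfloor$, and $I$ can be matched with $J$ so that
$|\langle u^\circ,p^\circ\rangle|\ge n^{-1/25}$ for each matched pair.
\item[(R2)] $\#I,\#J\le n^{4/5}$, and $\sum_{u\in I}\sum_{p\in J}b_pH_p(u)\ge\eta n^{0.49}$.
\end{enumerate}
The corresponding elements of $M$ are independent, so Lemma~\ref{lem:mean} counts these
witnesses. By the standard bound for spherical caps, the expected number of
witnesses for (R1) is at most
\[
 \big(2nN\exp(-n^{23/25}/2)\big)^{\lfloor n^{1/10}\rfloor}\le\exp(-n^{1.02}/3).
\]
For (R2), we need only count sets $J$ satisfying the bounds in (B). For such $J$, the
form $\sum_{p\in J}b_pH_p$ has trace zero and norm $O(\eta n^{2\eps})$. By concentration
on the sphere, its value at a vector of $\mathcal A$ with uniform direction is centered
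and subgaussian, with variance parameter $O(\eta^2n^{4\eps-1})$. For independent
directions $u^\circ$, the inequality in (R2) thus has probability at most
$\exp(-cn^{1.18-4\eps})$. The total measure of the tuples to be considered is
$\exp(O(n^{4/5}\log n))$. By Markov's inequality, with high probability
\begin{equation}\label{eq:resonant}
 \text{the resonant cosets have measure at most }\exp(-n^{1.01}).
\end{equation}

\emph{Step 3: frames in nonresonant cosets.} Assume (B), and take a frame in a
nonresonant coset. Call a vector $u$ of the frame \emph{bad} if
\[
 \sum_{p\in\cP}b_pH_p(u)\ge g^2/2\qquad\text{and}\qquad
 |u\pm\bar p|\ge1/20\ \text{ for all }p\in\cP\text{ and both signs}.
\]
We claim that fewer than $s/2$ vectors are bad.

First suppose that at least $s/4$ bad vectors $u$ have a partner $p(u)\in\cP$ with
$|\langle u^\circ,p(u)^\circ\rangle|\ge n^{-1/25}$. By \eqref{eq:bessel}, each $p$ is the
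partner of at most $C_0n^{2/25}$ vectors. Select pairs $(u,p(u))$ greedily. After each
selection, discard every pair having a direction whose inner product with one of
the two selected directions is at least $n^{-1/5}$ in absolute value. By (B) and
\eqref{eq:bessel}, this discards at most
\[
 2C_0n^{2/5}+2n^{2/5+2\eps}\cdot C_0n^{2/25}\le\sqrt n
\]
pairs. So we can select $\lfloor n^{1/10}\rfloor$ pairs. The Gram matrix of their
directions differs by $O(n^{-1/10})$ in norm from a block diagonal matrix with
$2\times2$ blocks. The second condition in the definition of a bad vector shows that
the blocks have eigenvalues at least $1/1000$. The selected vectors are therefore
independent and satisfy (R1), a contradiction.

Next suppose that there is a set $I_0$ of at least $s/4$ bad vectors with
$|\langle u^\circ,p^\circ\rangle|<n^{-1/25}$ for all $u\in I_0$ and $p\in\cP$. Form
$I\subseteq I_0$ and $J\subseteq\cP$ by retaining each element independently with
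probability $n^{-1/4}$. Then
\begin{equation}\label{eq:sample}
 \E\sum_{u\in I}\sum_{p\in J}b_pH_p(u)\ge n^{-1/2}\,\frac{sg^2}8\ge c\eta n^{1/2}.
\end{equation}
The matrix $(|H_p(u)|)_{u\in I_0,\,p\in\cP}$ has entries $O(n^{-2/25})$, and its row and
column sums are $O(n^{2\eps})$. By Chernoff's inequality, except with probability
$\exp(-cn^{1/75})$, all row and column sums of its $I\times J$ submatrix are at most
$n^{-1/15}$, and $\#I,\#J\le n^{4/5}$. The exceptional event contributes $o(\eta)$ to
\eqref{eq:sample}.

The nullity of a Gram matrix of unit vectors is at most the sum of the squares of
its off-diagonal entries. For the retained directions, (B) and \eqref{eq:bessel} bound
the expectation of this sum by
\[
 n^{-1/2}(s+N)(C_0+n^{2\eps})=O(n^{1/2+3\eps}).
\]
Delete as many vectors as the nullity, so that the rest are independent. Outside
the exceptional event, each deletion changes the sum in \eqref{eq:sample} by
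$O(\eta n^{-1/15})$. The expected total loss is
$O(\eta n^{1/2+3\eps-1/15})=o(\eta n^{1/2})$. Some outcome therefore satisfies (R2),
again a contradiction. This proves the claim.

\emph{Step 4: passage to every coset.} Represent $t\in\R^m/L$ by $(x,y)$ with
$y\in[-n^{-1/2},0]^\ell$. A ball of radius $n^{-2}$ embeds in $\T_0$ by (A), and its
measure is $n^{-2n}$. By \eqref{eq:squaring} and \eqref{eq:resonant}, this exceeds
$|U_\ell|$ plus $2^\ell$ times the measure of the resonant cosets. Hence there are
$h\in\R^n$ with $|h|\le n^{-2}$ and $z\in\{0,1\}^\ell$ such that $x-h+\chi(z,0)$ is
nonresonant and has a frame.

At least $s/2$ vectors of this frame are not bad. By \eqref{eq:bessel}, one of them,
say $u$, has $\langle u,\bar\theta\rangle=O(n^{-1/2})$. Put
$v=(u+h,\ y+z/\sqrt n)\in t$. Its second component has length at most
$\sqrt{\ell/n}=o(g)$, which gives the required bounds on $|v|^2$ and
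$\langle v,\theta\rangle$. If $\sum_pb_pH_p(u)<g^2/2$, then $\sum_pb_pH_p(v)<g^2$ by
\eqref{eq:crude}. Otherwise $u$ is within $1/20$ of the projection of a pinned vector.
Pinned vectors have second component $O(\sqrt\eta)$ by (B), so $v$ is at distance
less than $1/10$ from that vector.
\end{proof}

\section{Deformation of the Quadratic Form}\label{sec:deformation}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Take $(L,\tau)$ from Proposition~\ref{prop:random}. By (C), we may define
\[
 (c_p)=(\mathrm{Id}+Z)^{-1}b,\qquad Q(v)=|v|^2+\sum_{p\in\cP}c_pH_p(v).
\]
The numbers $b_p$ and $Z_{pq}$ and the forms $H_p$ are rational, so $Q$ is rational.
By construction,
\begin{equation}\label{eq:pinned}
 Q(p)=r^2-\kappa_0(\gamma)g^2\qquad\text{for every pinned }p\in\tau(\gamma).
\end{equation}

Applying (D) to pinned vectors gives $\|Zb\|_\infty\le2\eta n^{-2/5}$. Since
$c-b=-Zb+(\mathrm{Id}+Z)^{-1}Z(Zb)$, we obtain
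\[
 \|c-b\|_\infty\le\big(1+2n^{-1/5}\sqrt N\big)\|Zb\|_\infty
 =O(\eta n^{-1/10+\eps/2}).
\]
Together with \eqref{eq:crude}, this yields
\begin{align}
 Q(v)&=|v|^2+\sum_{p\in\cP}b_pH_p(v)+o(\eta)&&(|v|\le2),\label{eq:fine}\\
 |Q(v,w)-\langle v,w\rangle|&\le n^{-1+3\eps}|v||w|&&(v,w\in\R^m),\label{eq:operator}
\end{align}
where $Q(v,w)$ is the bilinear form of $Q$. In particular, $Q$ is positive definite.
We prove the theorem for the Euclidean structure defined by $Q$, while continuing
to write $|v|$ for the original norm. Thus
\[
 G(t)=\frac{r^2-\min_{v\in t}Q(v)}{g^2}.
\]
At the end, multiplying $Q$, $r^2$, and $g^2$ by a common denominator makes $L$ integral
and leaves $G$ unchanged. The image of $\tau$ is finite because $\tau$ is rational.

\emph{The minimal distance, (a), and (c).} Let $|\gamma|\le n$, and let
$v\in\tau(\gamma)$ be nonzero and not pinned. If $|v|^2>1+n^{-19/20}$, then $Q(v)>r^2$ by
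\eqref{eq:operator}. Otherwise $Q(v)=|v|^2+o(\eta)$ by (D) and \eqref{eq:fine}.

For $\gamma\in F$, such a vector has $|v|^2>r^2+g^2$, so $Q(v)>r^2$ in either case. Each
coset $\tau(\gamma)$ with $\gamma\in F$ contains a pinned vector by (E). Hence
\eqref{eq:pinned} shows that $L$ has minimal distance $r$, and that
\begin{equation}\label{eq:depth}
 G(\tau(\gamma))=\kappa_0(\gamma)\le\kappa(\gamma)\qquad(\gamma\in F\setminus\{0\}).
\end{equation}
If $\gamma\notin F$ and $|\gamma|\le n$, then (A) shows that $\tau(\gamma)$ contains no
pinned vector and that $Q\ge1-(d+2)\eta$ on it. Thus
$G(\tau(\gamma))\le(d+4)\eta/g^2=K\le\kappa(\gamma)$. If $|\gamma|>n$, then
$G(\tau(\gamma))\le r^2/g^2=O(n/\log n)$, which is less than $\kappa(\gamma)$ for large
$n$. This proves (a). Part (c) follows from (A) and \eqref{eq:operator}.

\emph{Proof of (b).} Suppose that $G(t)<1$, so that $Q>r^2-g^2=1+\eta+3g^2$ on $t$. A
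vector satisfying the first alternative in (E) has $Q(v)<1+\eta+2g^2+o(\eta)$ by
\eqref{eq:fine}. Hence every vector of $t$ supplied by (E) is within $1/10$ of a pinned
vector. In particular,
\[
 t=\tau(\gamma)+y,\qquad\gamma\in F,\quad|y|<1/10.
\]
The pair $(\gamma,y)$ is unique by (A). We have $Q(y)<(r/9)^2$, and therefore
$\gamma\ne0$, since otherwise $y$ would lie in $t$. If $y=0$, then \eqref{eq:depth} gives
$G(t)=\kappa_0(\gamma)<1$, so $\kappa(\gamma)=G(t)$.

Suppose that $y\ne0$. It suffices to find a pinned $p\in\tau(\gamma)$ with
$Q(p+y)<Q(p)$. Indeed, this gives $\kappa_0(\gamma)<G(t)<1$, and hence
$\kappa(\gamma)<G(t)$. Put $\theta=y/|y|$, and note that $n^{-1+3\eps}=o(g)$.

If $|y|\ge g$, apply (E) to $t$ and $\theta$. By the uniqueness of $(\gamma,y)$, the
resulting vector is $v=p+y$ with $p\in\tau(\gamma)$ pinned. By \eqref{eq:operator},
\[
 Q(p)-Q(p+y)=Q(y)-2Q(v,y)\ge|y|\big(|y|-g/2-o(g)\big)>0.
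\]
If $|y|<g$, apply (E) instead to $\tau(\gamma)+g\theta$ and $\theta$, and put
$p=v-g\theta\in\tau(\gamma)$. Then $|p|^2<1+\eta+\frac52g^2$, so $p$ is pinned, and
$\langle p,\theta\rangle<-3g/4$. By \eqref{eq:operator},
\[
 Q(p+y)-Q(p)=2Q(p,y)+Q(y)\le|y|\big(-3g/2+|y|+o(g)\big)<0.
\]
This proves (b) and completes the proof.
\end{proof}

\end{document}
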